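\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Bi}{\mathbf{B}_{\infty}^{-1,\infty}}
\newcommand{\Bq}{\mathbf{B}_{\infty}^{-1,q}}
\newcommand{\Bt}{\tilde{\mathbf{B}}_{\infty}^{-1,\infty}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}}

\begin{document}
\title[Blow-up of endpoint Besov norms]{Blow-up of the Besov norms $\mathbf{B}_{\infty}^{-1,q}$ and final profile of singular solutions of the Navier--Stokes equations}
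\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Résumé.} Si une solution $u$ des équations de Navier--Stokes dans $\R^n$, $n\ge3$, devient singulière à l'instant $T^*$, aucune de ses normes $\Bq$, $q<\infty$, ne reste bornée. Si sa norme $\Bi$ reste bornée, sa limite faible en $T^*$ est à distance strictement positive des champs de Schwartz. Les deux résultats sont quantitatifs.

\smallskip
\noindent\textbf{Abstract.} Suppose that a solution $u\in C([0,T^*[;L^n(\R^n)^n)$ of the Navier--Stokes equations, $n\ge 3$, becomes singular at time $T^*$. We show that none of its norms $\Bq$, $q<\infty$, stays bounded, with a triple logarithmic rate if $n=3$ and a quadruple logarithmic rate if $n\ge4$. If the norm $\Bi$ stays bounded, then the weak limit $u(T^*)$ lies at a positive distance in $\Bi$ from the Schwartz fields, and the norm $\Bq$ grows at least like $|\log(T^*-t)|^{1/q}$.

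\section{Introduction and statement of the results}

Throughout, $n\ge3$. The letters $C,c$ stand for positive constants depending only on $n$, and $X\lesssim Y$ means $X\le CY$. We write $\exp^{(k)}$ and $\log^{(k)}$ for the $k$-fold iterates of $\exp$ and $\log$, and we put
\[
\kappa=2\quad\text{if }n=3,\qquad \kappa=3\quad\text{if }n\ge4 .
\]
Balls are closed, $Q_r(x,t)=B(x,r)\times[t-r^2,t]$ and $Q_r=Q_r(0,0)$. For a vector field with Littlewood--Paley decomposition $f=S_0f+\sum_{j\ge0}\Delta_jf$, we set
\[
\|f\|_{\Bq}=\|S_0f\|_\infty+\big\|(2^{-j}\|\Delta_jf\|_\infty)_{j\ge0}\big\|_{\ell^q},\qquad 1\le q\le\infty .
\]
Let $\mathbf b$ be the space of those $f\in\Bi$ for which $2^{-j}\|\Delta_jf\|_\infty\to0$. It contains every $\Bq$ with $q<\infty$, as well as the closure $\Bt$ of the Schwartz fields in $\Bi$.

Consider a maximal mild solution $u\in C([0,T^*[;L^n(\R^n)^n)$ of
\begin{equation}
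\partial_tu-\Delta u+\mathbb P\nabla\cdot(u\otimes u)=0,\qquad \nabla\cdot u=0,\tag{NS}
\end{equation}
with $\mathbb P$ the Leray projector, and assume that $T^*<\infty$. The solution is smooth for $t>0$, and it is bounded together with its derivatives on compact subintervals of $]0,T^*[$ (see \cite{Lem,May}). By the estimate of Leray and Giga \cite{Gig},
\begin{equation}\label{leray}
\|u(t)\|_\infty\ge c\,(T^*-t)^{-1/2}.
\end{equation}
R.~May \cite{May} found a constant $\eps_*>0$, depending only on $n$, such that
\begin{equation}\label{may}
\limsup_{t\to T^*}\|u(t)-\omega\|_{\Bi}\ge\eps_*\qquad\text{for all }\omega\in\Bt .
\end{equation}
Related smallness criteria are due to A.~Cheskidov and R.~Shvydkoy \cite{CS} and to T.~Hmidi and D.~Li \cite{HL}.

Smallness has been removed in critical spaces with a finite integrability exponent. For $n=3$, L.~Escauriaza, G.~Seregin and V.~\v Sver\'ak \cite{ESS} proved that $u$ is unbounded in $L^3$. I.~Gallagher, G.~Koch and F.~Planchon \cite{GKP} did the same in $\dot B_p^{-1+3/p,q}$ for $3<p,q<\infty$. These norms in fact tend to infinity \cite{Ser,Alb}. T.~Tao \cite{Tao} obtained a triple logarithmic rate in $L^3$ along a sequence of times, and S.~Palasek \cite{Pal} a quadruple logarithmic rate in $L^n$ for $n\ge4$. For quantitative results in Besov spaces with $p<\infty$, see \cite{HNNZ}. D.~Albritton and T.~Barker \cite{AB} showed that a bound in $\dot B_p^{-1+3/p,\infty}$, $p<\infty$, even along a sequence of times, prevents the final profile from being small at small scales. Under a bound in $L^{3,\infty}$, T.~Barker and C.~Prange \cite{BP} proved that $\int|u(t)|^3$ grows at least logarithmically. For $p=\infty$, the large data results known to us require more structure: axial symmetry in the work of G.~Seregin and D.~Zhou \cite{SZ}, or a bound with $p<\infty$ on one component in that of W.~Wang and Z.~Zhang \cite{WZ}.

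We treat the endpoint $p=\infty$, in every dimension and with no structural assumption. The first theorem gives a lower bound for the lower limit in \eqref{may} whenever the upper limit is finite, however large it may be.

\begin{theorem}\label{th1}
There is a constant $C$, depending only on $n$, with the following property. Let $\omega\in\mathbf b$, suppose that
\[
M=2+\limsup_{t\to T^*}\|u(t)-\omega\|_{\Bi}<\infty ,
\]
and put $\eps(M)=1/\exp^{(\kappa)}(M^C)$. Then $u(t)$ has a limit $u^*$ in $\mathcal S'$ as $t\to T^*$, and
\begin{equation}\label{main1}
\liminf_{t\to T^*}\|u(t)-\omega\|_{\Bi}\ge\|u^*-\omega\|_{\Bi}\ge\limsup_{j\to\infty}2^{-j}\|\Delta_ju^*\|_\infty\ge\eps(M).
\end{equation}
Moreover, for every $t$ close enough to $T^*$ and every $1\le q<\infty$,
\begin{equation}\label{main2}
\|u(t)\|_{\Bq}\ge\eps(M)\Big(\log\frac1{T^*-t}\Big)^{1/q}.
\end{equation}
\end{theorem}

This contains \eqref{may}: either the upper limit there exceeds $1$, or the lower limit is at least $\eps(3)$. The second theorem assumes nothing beyond $T^*<\infty$.

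\begin{theorem}\label{th2}
There is $c>0$, depending only on $n$, such that for every $1\le q<\infty$,
\[
\limsup_{t\to T^*}\frac{\|u(t)\|_{\Bq}}{\big(\log^{(\kappa+1)}\frac1{T^*-t}\big)^{c}}=\infty .
\]
\end{theorem}

Since $L^n\hookrightarrow B_\infty^{-1,n}$ and $\dot B_p^{-1+n/p,q}\hookrightarrow B_\infty^{-1,q}$, Theorem \ref{th2} implies the criteria of \cite{ESS,GKP} and the blow-up rates of \cite{Tao,Pal}.

\begin{remark}
Suppose that a singular solution satisfies $|u(x,t)|\le C_u/(|x|+\sqrt{T^*-t})$ near $T^*$, which is the natural bound for a discretely self-similar singularity. Then $\|\Delta_ju(t)\|_\infty=O(\min(2^j,(T^*-t)^{-1/2}))$. For such a solution Theorem \ref{th2} fails at $q=\infty$, and the growth in \eqref{main2} is exact up to a constant. A computer-assisted construction of a discretely self-similar singularity has been announced by L.~Alp\"oge and T.~Buckmaster and awaits validation (see the account in \cite{NGS}); we make no use of it. We do not prove that the upper limit in Theorem \ref{th2} is a limit, nor that the lower bound in \eqref{main1} can be made independent of $M$.
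\end{remark}

The next statement removes the hypothesis on one component from the criterion of \cite{WZ}. Here $VMO^{-1}$ is the closure of the Schwartz fields in $BMO^{-1}$.

\begin{corollary}
If $u$ is bounded in $BMO^{-1}$ near $T^*$, then $u^*\notin VMO^{-1}$.
\end{corollary}

\begin{proof}
We have $BMO^{-1}\hookrightarrow\Bi$, hence $VMO^{-1}\subset\mathbf b$. Theorem \ref{th1} with $\omega=0$ gives $u^*\notin\mathbf b$.
\end{proof}

The arguments of \cite{ESS,Tao} apply backward uniqueness in an exterior domain, or in a very wide annulus, where the solution is regular. Such a region comes from spatial decay, which a bound in $\Bi$ does not provide. We start instead from one small ball of regularity. If the final vorticity is small, a Carleman inequality and a continuity argument show that this ball grows linearly in logarithmic time, until it covers the point under study.

We now collect the tools. The first two lemmas are classical. Fix a radial function $\psi\ge0$ in $C_c^\infty(B(0,1))$ with integral $1$, and let $\psi_r=r^{-n}\psi(\cdot/r)$. Set
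\[
[f]_R=\sup_{0<r\le R}r\|e^{r^2\Delta}f\|_\infty .
\]
The vorticity of a field $v$ is the matrix $\Omega=(\partial_jv_i-\partial_iv_j)_{i,j}$.

\begin{lemma}\label{besov}
\emph{(i)} The norm $[\,\cdot\,]_1$ is equivalent to that of $\Bi$, and $[\omega]_R\to0$ as $R\to0$ if $\omega\in\mathbf b$. For $r\le R$ and $2^{-j}\le R$,
\[
r\|\psi_r*f\|_\infty+r^2\|\nabla\psi_r*f\|_\infty+2^{-j}\|S_jf\|_\infty+2^{-j}\|\Delta_jf\|_\infty\lesssim[f]_R .
\]
\emph{(ii)} If $v$ is smooth and divergence free, then $v=\psi_r*v+k_r*\Omega$, where the kernel $k_r$ is supported in $B(0,r)$ and $|k_r(x)|\lesssim|x|^{1-n}$.
\end{lemma}

Part (i) follows by scaling from the heat characterization of Besov spaces \cite{Lem}. For (ii), use $\Delta v_i=\sum_j\partial_j\Omega_{ij}$ and the fact that the Newtonian potential of $\delta_0-\psi_r$ vanishes outside $B(0,r)$.

The vorticity of a smooth solution $v$ of (NS) satisfies
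\begin{equation}\label{vort}
|\partial_t\Omega-\Delta\Omega|\le|v||\nabla\Omega|+C|\nabla v||\Omega| .
\end{equation}
We use Serrin's interior regularity theorem \cite{Serrin} in the following quantitative form (see also the appendix of \cite{CSTY}).

\begin{lemma}\label{serrin}
If $v$ is a smooth solution and $|v|\le1/r$ on $Q_r(z)$, then for every $k\ge0$ we have $|\nabla^kv|\le C_kr^{-k-1}$ and $|\partial_t\nabla^k\Omega|\le C_kr^{-k-4}$ on $Q_{r/2}(z)$, where $C_k$ depends only on $k$ and $n$.
\end{lemma}

The three remaining lemmas concern the backward heat operator $P=\partial_s+\Delta$, acting on vector-valued functions. We begin with the usual commutator computation.

\begin{lemma}\label{comm}
Let $f$ be smooth and compactly supported in $\R^n\times[s_0,1[$. Let $\varphi$ be real and smooth near the support of $f$, and let $\mu(s)>0$ be smooth. Put
\[
g=e^\varphi f,\qquad V=|\nabla\varphi|^2-\partial_s\varphi,\qquad H=\Delta+V,\qquad \cT=-\partial_s+2\nabla\varphi\cdot\nabla .
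\]
Then
\begin{multline*}
\iint\mu\Big\{|Hg|^2+\frac{\mu'}\mu|\nabla g|^2+4D^2\varphi(\nabla g,\nabla g)+\Big(\cT V-\frac{\mu'}\mu V-\Delta^2\varphi\Big)|g|^2\Big\}\\
\le\iint\mu e^{2\varphi}|Pf|^2+\int(\mu V|g|^2)(x,s_0)\,dx .
\end{multline*}
\end{lemma}

\begin{proof}
We have $e^\varphi Pf=Hg+H'g$ with $H'=\partial_s-2\nabla\varphi\cdot\nabla-\Delta\varphi$. Hence $e^{2\varphi}|Pf|^2\ge|Hg|^2+2Hg\cdot H'g$. Integration by parts in $x$ gives
\[
2\int Hg\cdot H'g=\frac d{ds}\int(V|g|^2-|\nabla g|^2)+\int\big\{4D^2\varphi(\nabla g,\nabla g)+(\cT V-\Delta^2\varphi)|g|^2\big\}.
\]
Multiply by $\mu$, integrate by parts in $s$, and drop the term $\mu\int|\nabla g|^2$ at $s_0$, which has the favourable sign.
\end{proof}

The next lemma is a variant of the unique continuation estimates of \cite{ESS,EFV,Tao}.

\begin{lemma}\label{uc}
There is $C_*$, depending only on $n$, with the following property. Let $\varrho\ge2$ and $\alpha\ge C_*\varrho^2$. Let $w$ be smooth on $B(0,C_*\varrho)\times[0,1]$, with
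\begin{equation}\label{unit}
|Pw|\le|w|+|\nabla w|,\qquad|w|+|\nabla w|+|\partial_sw|\le1 .
\end{equation}
If $|w(\cdot,0)|\le\varrho^{-60\alpha}$ on $B(0,1)$, then $|w(\cdot,\varrho^2/\alpha)|\le e^{-\alpha/(n+3)}$ on $B(0,\varrho)$.
\end{lemma}

\begin{proof}
Put $s_1=\varrho^2/\alpha$ and $s_0=\varrho^{-20}s_1$, and translate time so that $w$ starts at $s_0$. Let $f=\chi w$, where the cutoff $\chi$ equals $1$ if $|x|\le C_*\varrho/2$ and $s\le1/2$, and vanishes if $|x|\ge3C_*\varrho/4$ or $s\ge3/4$. Take
\[
\mu=se^{10s},\qquad\varphi=-\frac{|x|^2}{8s}-\alpha\log s+20\alpha s .
\]
Then $4D^2\varphi=-I/s$, $V=-\frac{|x|^2}{16s^2}+\frac\alpha s-20\alpha$, and
\[
\cT V-\frac{\mu'}\mu V=10|\nabla\varphi|^2+\frac{10\alpha}s+200\alpha .
\]
So the left side in Lemma \ref{comm} is at least $5\iint\mu e^{2\varphi}(|f|^2+|\nabla f|^2)$. Since $|Pf|^2\le3|f|^2+3|\nabla f|^2+C\mathbf 1_{\{\chi\ne1\}}$, we obtain
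\begin{equation}\label{uc1}
\iint s\,e^{2\varphi}|f|^2\lesssim\iint_{\{\chi\ne1\}}e^{2\varphi}+\alpha\int(e^{2\varphi}|f|^2)(x,s_0)\,dx .
\end{equation}

For $C_*$ large, both integrands on the right are at most $s_1^{-2\alpha}e^{-10\alpha}e^{-|x|^2/8}$. For $s\ge1/2$, this follows from $s_1\le e^{-26}$. For $|x|\ge C_*\varrho/2$, it follows from
\[
s^{-2\alpha}e^{-C_*^2\varrho^2/(32s)}\le\big(64/(C_*^2s_1)\big)^{2\alpha}.
\]
At $s=s_0$ we have $e^{2\varphi}\le s_1^{-2\alpha}(e\varrho)^{40\alpha}e^{-\alpha\varrho^{18}|x|^2/4}$. This suffices for $|x|\ge1$, and for $|x|\le1$ we also use $|f|^2\le\varrho^{-120\alpha}$.

On $U=B(0,2\varrho)\times[s_1,3s_1]$ we have $f=w$, $s\ge1/\alpha$ and $e^{2\varphi}\ge s_1^{-2\alpha}e^{-4\alpha}$. Thus \eqref{uc1} gives $\iint_U|w|^2\lesssim\alpha^2e^{-6\alpha}$. Let $\ell=e^{-\alpha/(n+3)}$, so that $\ell\le s_1$. If $|w(x,s_0+s_1)|>\ell$ for some $|x|\le\varrho$, the Lipschitz bound in \eqref{unit} gives $\iint_U|w|^2\gtrsim\ell^{n+3}=e^{-\alpha}$. This is impossible for $C_*$ large.
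\end{proof}

The last lemma is a Carleman inequality in a moving ball. Its weight is a Gaussian with a logarithmic convexification. The latter will absorb a drift as large as a multiple of the inverse distance to the boundary.

\begin{lemma}\label{carl}
There is $C_0\ge16$, depending only on $n$, with the following property. Let $\beta>0$, $m\ge1$ and $0<\sigma<1$. For $\sigma\le s\le1$ put
\[
b=\beta\log\frac1s,\quad\rho=b-|x|^2,\quad Y=b+\beta,\quad a=\frac1s+\frac{mY}{\rho^2},\quad\varphi=\frac\rho{8s}-m\log\rho .
\]
If $f$ is smooth on $\R^n\times[\sigma,1]$ and supported in $\{\rho\ge C_0ms\}$, then
\[
\iint s^{3/2}a\Big(|\nabla f|^2+\frac Y{s^2}|f|^2\Big)e^{2\varphi}\lesssim\iint s^{3/2}|Pf|^2e^{2\varphi}+\sigma^{-1/2}\int(Y|f|^2e^{2\varphi})(x,\sigma)\,dx .
\]
\end{lemma}

\begin{proof}
We apply Lemma \ref{comm} with $\mu=s^{3/2}$. Since $-\log\rho$ is convex in $x$, we have $4D^2\varphi\ge-I/s$, so the two gradient terms have a nonnegative sum.

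Put $\gamma=1-8ms/\rho\in[\frac12,1]$ and $X=\gamma|x|^2+\beta$. Then
\[
\nabla\varphi=-\frac{\gamma x}{4s},\qquad V=\frac{\gamma^2|x|^2+2\rho+2\beta\gamma}{16s^2}.
\]
As $Y=|x|^2+\rho+\beta$, we have $Y/(64s^2)\le V\le Y/(8s^2)$. Also $|\nabla\varphi|^2\le V$. From
\[
\cT|x|^2=-\frac{\gamma|x|^2}s,\qquad\cT\rho=\frac Xs,\qquad\cT\gamma=\frac{8m}\rho+\frac{8mX}{\rho^2}
\]
we get
\[
\cT V-\frac{3V}{2s}=\frac V{2s}+\frac{mX^2}{s^2\rho^2}+\frac{mX}{s^2\rho}+\frac{2X-\gamma^3|x|^2}{16s^3}.
\]
All four terms are nonnegative. Since $Y^2\le8X^2+2\rho^2$ and $ms\le Y$, the first two add up to at least $caY/s^2$. On the other hand,
\[
|\Delta^2\varphi|\lesssim mY^2/\rho^4\le C_0^{-2}aY/s^2 .
\]
For $C_0$ large, the right side of the desired inequality therefore controls
\[
\iint s^{3/2}\big(|Hg|^2+aYs^{-2}|g|^2\big).
\]

To recover the gradient, note that $a\lesssim Y/s^2$ and $|\Delta a|\lesssim aY/\rho^2\le aY/s^2$ on the support of $f$. Hence
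\[
\int a|\nabla g|^2=-\int a\,g\cdot Hg+\int\big(aV+\tfrac12\Delta a\big)|g|^2\lesssim\int\big(|Hg|^2+aYs^{-2}|g|^2\big).
\]
We conclude with $e^{2\varphi}|\nabla f|^2\le2|\nabla g|^2+2V|g|^2$.
\end{proof}

\section{Proof of the theorems}

For $M\ge2$ and $R>0$, let $\cA(M,R)$ be the set of smooth solutions $v\in C([-R^2,0];L^n)$ of (NS), bounded together with their derivatives, such that $[v(t)]_R\le M$ for all $t$. We write $\Omega$ for the vorticity of $v$ and $p=(-\Delta)^{-1}\partial_i\partial_j(v_iv_j)$ for its pressure. If $v\in\cA(M,R)$ and $t_0\le0$, the solution
\[
rv(x_0+rx,t_0+r^2t),
\]
which we call $v$ \emph{rescaled by $r$ at $(x_0,t_0)$}, belongs to $\cA(M,R')$ whenever $r^2R'^2+|t_0|\le R^2$. Since $M\ge2$, constants can be absorbed into powers of $M$.

There are six steps. The first two give partial regularity with constants polynomial in $M$, and the third propagates smallness of the vorticity. The fourth is the main one. The last two deduce the theorems.

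\step{1}{If $v\in\cA(M,4)$, then for every ball $B$ of radius $1$,}
\begin{equation}\label{energy}
\sup_{-4\le t\le0}\int_B|v|^2+\int_{-4}^0\Big(\int_B(|\nabla v|^2+|v|^4)+\inf_{\bar p\in\R}\int_B|p-\bar p|^2\Big)dt\lesssim M^8 .
\end{equation}
The idea is that of \cite{SZ}, where $n=3$. We first check that, for $r\le1$ and at each time,
\begin{equation}\label{L4}
\int_{B(x_0,r)}|v|^4\lesssim M^2\int_{B(x_0,2r)}(|\nabla v|^2+r^{-2}|v|^2).
\end{equation}
By scaling we may take $r=1$. Let $F$ be the Hardy--Littlewood maximal function of $|\Omega|\mathbf 1_{B(x_0,2)}$. By Lemma \ref{besov}, $|v|\lesssim M/\ell+\ell F$ on $B(x_0,1)$ for all $\ell\le1$. As in Hedberg's inequality, we optimize in $\ell$: this gives $|v|^2\lesssim MF$ where $F\ge M$, and $|v|\lesssim M$ elsewhere. So $|v|^4\lesssim M^2(F^2+|v|^2)$, and \eqref{L4} follows from the maximal theorem.

Let $\vartheta=(t+16)^2$ on $[-16,0]$, and consider the finite quantities
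\[
Z=\sup_B\Big(\sup_t\vartheta\int_B|v|^2+\int\vartheta\int_B|\nabla v|^2\Big),\qquad W=\sup_B\int\vartheta\int_B|v|^4 ,
\]
where $B$ ranges over unit balls. Split $v\otimes v$ into its parts inside and outside $B(x_0,4)$. The Calder\'on--Zygmund inequality for the first part and the bound on the gradient of the kernel for the second give
\[
\inf_{\bar p}\|p-\bar p\|_{L^2(B(x_0,2))}\lesssim\int(1+|y|)^{-n-1}\|v\|^2_{L^4(B(x_0+y,1))}\,dy .
\]
By Minkowski's inequality, the left side has norm $\lesssim W^{1/2}$ in $L^2(\vartheta\,dt)$. Now use the local energy identity
\begin{equation}\label{lei}
\frac d{dt}\int|v|^2\zeta+2\int|\nabla v|^2\zeta=\int|v|^2(\partial_t+\Delta)\zeta+\int\big(|v|^2+2(p-\bar p(t))\big)v\cdot\nabla\zeta ,
\end{equation}
with $\zeta$ equal to $\vartheta$ times a spatial cutoff. Since $\vartheta'=2\vartheta^{1/2}$, H\"older's inequality yields $Z\lesssim W^{1/2}+W^{3/4}$. By \eqref{L4}, $W\lesssim M^2Z$. Hence $Z\lesssim M^6$ and $W\lesssim M^8$, which proves \eqref{energy}.

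\step{2}{There is $C_1\ge1$ such that, with $K=M^{C_1}$, every $v\in\cA(M,4)$ satisfies}
\begin{equation}\label{epsreg}
\iint_{Q_1}|\Omega|\le\frac1K\quad\Longrightarrow\quad|v|+|\nabla v|\le K\ \text{ on }Q_{1/16}.
\end{equation}
We follow the scheme of \cite{CKN}, which \eqref{L4} allows us to close in any dimension; compare \cite{Pal} for solutions bounded in $L^n$. For $z=(x,t)\in Q_{1/4}$ and $r\le1/4$, put
\begin{gather*}
\cE(r)=r^{2-n}\Big(\sup_{[t-r^2,t]}\int_{B(x,r)}|v|^2+\iint_{Q_r(z)}|\nabla v|^2\Big),\\
\cC(r)=r^{1-n}\iint_{Q_r(z)}|v|^3,\qquad\cP(r)=r^{1-n}\int_{t-r^2}^t\inf_{\bar p}\int_{B(x,r)}|p-\bar p|^{3/2}.
\end{gather*}
For $0<\theta\le1/4$ we have
\begin{align}
\cE(\theta r)&\lesssim\theta^2\cE(r)+\theta^{1-n}\big(\cC(r/2)+\cP(r)\big),\label{i1}\\
\cP(\theta r)&\lesssim\theta^{5/2}\cP(r)+\theta^{1-n}\cC(r/2),\label{i2}\\
\cC(r/2)&\lesssim M\cE(r)^{1+\frac1{2n-2}}.\label{i3}
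\end{align}
To check these, rescale to $z=0$ and $r=1$. For \eqref{i1}, take for $\zeta$ in \eqref{lei} the backward heat kernel with pole $(0,\theta^2)$, cut off between $Q_{1/4}$ and $Q_{1/2}$. Then $\zeta\gtrsim\theta^{-n}$ on $Q_\theta$, $|\nabla\zeta|\lesssim\theta^{-n-1}$ and $|(\partial_t+\Delta)\zeta|\lesssim1$. For \eqref{i2}, write $p$ as the pressure generated by $v\otimes v\,\mathbf 1_{B(0,1/2)}$ plus a function harmonic in $B(0,1/2)$, and use the interior gradient estimate for the latter. For \eqref{i3}, the parabolic Sobolev inequality and \eqref{L4} give
\[
\iint_{Q_{1/2}}|v|^{2+2/n}\lesssim\cE(1)^{1+1/n},\qquad\iint_{Q_{1/2}}|v|^4\lesssim M^2\cE(1),
\]
and we interpolate with weight $n/(2n-2)$ on the first integral.

Let $\Phi=\cE+\theta^{-n}\cP$. Fixing $\theta$ small in terms of $n$, we deduce from \eqref{i1} and \eqref{i2} that
\begin{equation}\label{iter}
\Phi(\theta r)\le\tfrac14\Phi(r)+C\cC(r/2).
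\end{equation}
By \eqref{i3}, if $C_2$ is large enough, then $\Phi(r)\le M^{-C_2}$ implies $\Phi(\theta r)\le\Phi(r)$.

We next reach this threshold. Let $\eta=\iint_{Q_1}|\Omega|$ and write $v=\psi_{1/2}*v+k_{1/2}*\Omega$ on $Q_{1/2}$. The first term is $O(M)$. The second is $O(\eta)$ in $L^1$ and, by \eqref{energy}, $O(M^2)$ in $L^4$. Therefore $\cC(r)\lesssim M^6(r^3+r^{1-n}\eta^{1/3})$. With $r_k=\theta^k/4$, \eqref{energy} and \eqref{iter} give
\[
\Phi(r_k)\lesssim M^8\big(2^{-k}+\theta^{-kn}\eta^{1/3}\big).
\]
Choose $k$ of order $\log M$, and then $C_1$ large, so that $\Phi(r_k)\le M^{-C_2}$ when $\eta\le1/K$. Then $r_k\ge M^{-C}$, and
\begin{equation}\label{small}
\cE(r)\lesssim M^{-C_2}\qquad\text{for all }z\in Q_{1/4}\text{ and }r\le r_k .
\end{equation}

Finally, let $e(x,t)=\frac14-\max(|x|,|t|^{1/2})$, and let $z_1=(x_1,t_1)$ maximize $e|v|$ on $Q_{1/4}$. Suppose that the maximum exceeds $1/r_k$. Then $\ell=1/(2|v(z_1)|)$ is smaller than both $r_k$ and $e(z_1)/2$, so $|v|\le1/\ell$ on $Q_\ell(z_1)$. By Lemma \ref{serrin}, $|v(\cdot,t_1)|\ge1/(4\ell)$ on $B(x_1,c\ell)$. Thus $\cE(\ell)\ge c$ at $z_1$, which contradicts \eqref{small} for $C_2$ large. Hence $|v|\le8/r_k$ on $Q_{1/8}$. Lemma \ref{serrin} now gives \eqref{epsreg}, after increasing $C_1$.

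\step{3}{There is $C_3$ with the following property. Let $v\in\cA(M,4)$, $L\ge1$ and $|y|\le L$. If}
\begin{equation}\label{far}
|\Omega|\le1/\exp^{(\kappa-1)}\big((ML)^{C_3}\big)\quad\text{on }B(y,2)\times[-1,0],
\end{equation}
\emph{then $|v(0,0)|+|\nabla v(0,0)|\le K$.}

As in \cite{Tao,Pal}, we use short time intervals of regularity if $n=3$, and chains of balls if $n\ge4$. Let $r=(ML)^{-C}$, with $C$ large. For $z=(x,t)\in Q_1$, let $\Sigma_x$ be the ball $B(x+y,C_*L)$ if $n=3$, and the segment $[x,x+y]$ if $n\ge4$. Put
\[
T_z=\bigcup_{x'\in\Sigma_x}Q_r(x',t).
\]
A given point belongs to $T_z$ for a set of $z\in Q_1$ of measure $O(r^2)$ if $n=3$, and $O(r^{n+1})$ if $n\ge4$. In both cases this is $O(r^{n-1})$, so Fubini's theorem and \eqref{energy} give
\[
\int_{Q_1}\Big(\iint_{T_z}|\Omega|^2\Big)dz\lesssim r^{n-1}L^nM^8 .
\]
Call $z$ \emph{good} if $r^{2-n}\iint_{T_z}|\Omega|^2\le|Q_1|^{-1}K^{-2}$. The other points of $Q_1$ form a set of measure $\lesssim rL^nM^8K^2$.

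Let $z=(x,t)$ be good and $x'\in\Sigma_x$. By Step 2, rescaled by $r$ at $(x',t)$, we have $|v|\le K/r$ on $Q_{r/16}(x',t)$. Put $\delta=cr/K$ with $c$ small, and
\[
w(\xi,s)=\delta^2\Omega(x+\delta\xi,t-\delta^2s).
\]
By Lemma \ref{serrin} and \eqref{vort}, $w$ satisfies \eqref{unit} whenever $0\le s\le2$ and $x+\delta\xi$ is within $2C_*\delta$ of $\Sigma_x$. On $B(y/\delta,1)$, the function $|w(\cdot,0)|$ is at most the right side of \eqref{far}.

If $n=3$, apply Lemma \ref{uc} once, with centre $y/\delta$, $\varrho=L/\delta$ and $\alpha=C_*\varrho^2$. If $n\ge4$, apply it $J=\lceil L/\delta\rceil$ times in succession, with $\varrho=2$ and
\[
\text{centres }\Big(1-\frac{j-1}J\Big)\frac y\delta,\qquad\alpha_j=\frac{(60(n+3))^{J-j}}\delta,\qquad1\le j\le J .
\]
Consecutive centres are at distance at most $1$, and $e^{-\alpha_j/(n+3)}\le2^{-60\alpha_{j+1}}$. So each conclusion supplies the next hypothesis. The total time used is $\sum4/\alpha_j\le8\delta\le1$. In both cases the initial smallness follows from \eqref{far} if $C_3$ is large.

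We obtain a number $\tau\in[0,1]$, independent of $z$, such that
\[
|\Omega(x,t-\tau\delta^2)|\le\delta^{-2}e^{-1/((n+3)\delta)}\qquad\text{for all good }(x,t).
\]
On the rest of $Q_1$ we use the Cauchy--Schwarz inequality and \eqref{energy}:
\[
\iint_{Q_1}|\Omega|\lesssim\delta^{-2}e^{-1/((n+3)\delta)}+M^4\big(rL^nM^8K^2+\delta^2\big)^{1/2}.
\]
By the choice of $r$, the integral is at most $1/K$, and Step 2 applies.

\step{4}{There are $C_4$ and $C_5$ such that, with $h=1/\exp^{(\kappa)}(M^{C_4})$, every $v\in\cA(M,4)$ satisfies}
\begin{equation}\label{key}
|\psi_h*\Omega(\cdot,0)|\le h\ \text{ on }B(0,3)\quad\Longrightarrow\quad|v(0,0)|\le C_5K .
\end{equation}

\emph{(a) A first ball of regularity.} Averaging \eqref{energy} over centres, we find for each $\delta\le1/2$ a point $x_1\in B(0,1/2)$ with
\[
\delta^{2-n}\iint_{Q_\delta(x_1,0)}|\Omega|^2\lesssim\delta^2M^8 .
\]
For a suitable $\delta=M^{-C}$, Step 2 applies in this cylinder. Put $D=16/\delta$ and replace $v$ by its rescaling by $1/D$ at $(x_1,0)$. Now $v\in\cA(M,4D)$ and
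\begin{equation}\label{hole}
|v|+|\nabla v|\le K\ \text{ on }Q_1,\qquad|\psi_{hD}*\Omega(\cdot,0)|\le h\ \text{ on }B(0,2D).
\end{equation}
With $K'=C_5K$, it suffices to show that $|v(\cdot,0)|\le K'/D$ on $B(0,D)$.

\emph{(b) The continuity argument.} Define
\[
m=C_6K'^2,\quad A=C_7m,\quad L=10D^2A,\quad\sigma=1/\exp^{(\kappa-1)}(M^{C_8}),\quad\Lambda=\log\frac1\sigma .
\]
The constants $C_5,C_6,C_7,C_8$ are taken large in this order, and then $C_4$ is chosen so that $h\le e^{-1/\sigma^2}$. The numbers $D,K',m,A,L$ are bounded by powers of $M$ independent of $C_8$, whereas $\Lambda\ge M^{C_8}$.

We use the reversed time $s=\sigma-t\in[\sigma,1]$, and regard $v$ and $\Omega$ as functions of $(x,s)$. For $0\le\beta\le\beta_0:=4D^2/\Lambda\le1$, let $b,\rho,Y,a,\varphi$ be as in Lemma \ref{carl}. Note that $b\le4D^2$. Put
\[
d=\sqrt{b(s)}-|x|,\qquad N(\beta)=\max_{\sigma\le s\le1,\ \rho\ge0}\big(d|v|+d^2|\nabla v|\big).
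\]
On $\{\rho\ge0\}$ we have $d\sqrt b\le\rho\le2d\sqrt b$. Since $v$ is smooth, $N$ is continuous, and $N(0)=0$. We shall prove that, for $0<\beta\le\beta_0$,
\begin{equation}\label{boot}
N(\beta)\le2K'\quad\Longrightarrow\quad N(\beta)\le K'.
\end{equation}
It follows that $N(\beta_0)\le K'$. For $\beta=\beta_0$ and $s=\sigma$ we have $\sqrt b=2D$, so $d\ge D$ on $B(0,D)$, and this is the required bound. From now on assume $N(\beta)\le2K'$.

\emph{(c) The vorticity is small inside the moving ball.} We claim that
\begin{equation}\label{tiny}
|\Omega|+|\nabla\Omega|\le\sigma\qquad\text{wherever }\rho\ge A\Lambda s .
\end{equation}

We first need rough bounds. Let $\rho(x,s)\ge s$. On $B(x,\sigma^4)\times[s,s+\sigma^8]$, the function $\rho$ differs from $\rho(x,s)$ by at most $\sigma^3$. There we have $\rho\ge\sigma/2$, hence $d\ge\sigma/(8D)$ and $|v|\le\sigma^{-4}$. By Lemma \ref{serrin},
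\begin{equation}\label{rough}
|\Omega|+|\nabla_{x,s}\Omega|+|\nabla_{x,s}\nabla\Omega|\le\sigma^{-C}\quad\text{on }B(x,\sigma^4/2)\times[s,s+\sigma^8/4].
\end{equation}
For $s=\sigma$, together with \eqref{hole}, this gives
\begin{equation}\label{final}
|\Omega|\le h+hD\sigma^{-C}\qquad\text{on }\{s=\sigma,\ \rho\ge\sigma\}.
\end{equation}

Let $\nu=C_0m$ and $f=\chi(\rho/(\nu s))\,\Omega$, where $\chi$ is smooth, $\chi=0$ on $]-\infty,1]$ and $\chi=1$ on $[2,\infty[$. By \eqref{vort} and \eqref{rough},
\[
|Pf|\le|v||\nabla f|+C|\nabla v||f|+\sigma^{-C}\mathbf 1_{\{\nu s\le\rho\le2\nu s\}} .
\]
On the support of $f$ we have $d^{-2}\le4Y/\rho^2\le4\min(a/m,Y/s^2)$. Our assumption on $N(\beta)$ therefore gives
\[
|v|^2\le\frac{16K'^2}m\,a,\qquad|\nabla v|^2\le\frac{64K'^2}m\,\frac{aY}{s^2}.
\]
For $C_6$ large, the first two terms in the bound for $Pf$ are thus absorbed by the left side in Lemma \ref{carl}.

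On the layer $\{\nu s\le\rho\le2\nu s\}$ we have $e^{2\varphi}\le e^{\nu/2}\sigma^{-2m}\le\sigma^{-3m}$. At $s=\sigma$, on the support of $f$, we have $e^{2\varphi}\le e^{D^2/\sigma}\sigma^{-2m}$; there we use \eqref{final} and $h^2e^{D^2/\sigma}\le1$. Hence Lemma \ref{carl} yields
\[
\iint(|f|^2+|\nabla f|^2)e^{2\varphi}\le\sigma^{-Cm},
\]
with $C$ independent of $C_7$ and $C_8$. Where $\rho\ge A\Lambda s/2$, we have $f=\Omega$ and $e^{2\varphi}\ge\sigma^{-A/8}(4D^2)^{-2m}$. So
\[
\iint_{\{\rho\ge A\Lambda s/2\}}(|\Omega|^2+|\nabla\Omega|^2)\le\sigma^{A/8-Cm}.
\]
If \eqref{tiny} failed at some point, \eqref{rough} would make this integral at least $\sigma^{C}$. This is impossible for $C_7$ large, and \eqref{tiny} is proved.

\emph{(d) Proof of \eqref{boot}.} Fix $(x,s)$ with $d>0$. If $b(s)\le1$, then $d|v|+d^2|\nabla v|\le K$ by \eqref{hole}. Suppose that $b(s)>1$, and put $\lambda=A\Lambda s$. Then
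\[
s<e^{-1/\beta}\le e^{-\Lambda/(4D^2)}\lesssim D^6\Lambda^{-3}.
\]
For $C_8$ large we therefore have $L\lambda\le1/2$ and $\lambda^2\le s$.

Assume first that $d\ge2\lambda$. Then $\rho(\cdot,s)\ge\lambda$ on $B(x,d/2)$, so \eqref{tiny} holds there. Lemma \ref{besov} with $r=d/2\le D$ gives
\[
d|v|+d^2|\nabla v|\lesssim M+D^3\sigma\lesssim K .
\]
The implied constant does not depend on $C_5$, so the left side is at most $K'$ for $C_5$ large.

Assume now that $d<2\lambda$. Then $|x|\ge1/2$; put $y=-Lx/|x|$. For $s\le s'\le s+\lambda^2$,
\[
b(s)-b(s')\le\beta\lambda^2/s=\beta\Lambda A\lambda\le4D^2A\lambda\le\tfrac12 .
\]
Since $b(s)>1$, it follows that $\sqrt{b(s')}\ge\sqrt{b(s)}-4D^2A\lambda\ge1/2$. For $x'\in B(x+\lambda y,2\lambda)$ we get
\[
d(x',s')\ge(L-2-4D^2A)\lambda\ge4\lambda,\qquad\rho(x',s')\ge2\lambda\ge A\Lambda s' .
\]
Thus $|\Omega(x',s')|\le\sigma$ by \eqref{tiny}. Return to the time $t=\sigma-s$ and rescale $v$ by $\lambda$ at $(x,t)$. The result belongs to $\cA(M,4)$, and its vorticity is at most $\sigma$ on $B(y,2)\times[-1,0]$. For $C_8$ large, this implies \eqref{far}. Step 3 gives $\lambda|v|+\lambda^2|\nabla v|\le K$ at our point, so $d|v|+d^2|\nabla v|\le4K\le K'$. This proves \eqref{boot}, and with it \eqref{key}.

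\step{5}{Let $v\in\cA(M,R)$ with $R\le1$, and put $\eps=h^5$. Call $j\ge0$ active if $\|\Delta_jv(0)\|_\infty\ge\eps2^j$. If}
\begin{equation}\label{range}
0<r\le\eps R\quad\text{and}\quad\eps r\|v(0)\|_\infty\ge1,
\end{equation}
\emph{then there is an active $j$ with $\eps\le2^jr\le1/\eps$.}

Suppose not, and let $j_0$ be the least integer with $2^{j_0}r\ge\eps$. Then $2^{-j_0}\le R$. Write $v(0)=S_{j_0}v(0)+\sum_{j\ge j_0}\Delta_jv(0)$, and use Lemma \ref{besov}(i) together with
\[
\|\nabla\psi_{hr}*\Delta_jv(0)\|_\infty\lesssim(hr)^{-1}\min\big(1,(2^jhr)^{-2}\big)\|\Delta_jv(0)\|_\infty .
\]
Treating separately the low frequencies, the range $\eps\le2^jr\le1/\eps$ and the high frequencies, we find
\[
r^2\|\psi_{hr}*\Omega(0)\|_\infty\lesssim\frac{M\eps}h+\frac\eps{h^2}+\frac{M\eps}{h^3}\lesssim Mh^2 .
\]
The left side is thus at most $h$. Step 4, rescaled by $r$ at any point $(x_0,0)$, gives $r\|v(0)\|_\infty\le C_5K<1/\eps$. This contradicts \eqref{range}.

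We now count scales, as in \cite{Tao,BP}. The radii $r=\eps^{3i}R$, $i\ge1$, give disjoint ranges of $j$. Hence
\begin{equation}\label{count}
\#\{j\text{ active}\}\ge\frac{\log(R\|v(0)\|_\infty)}{3\log(1/\eps)}-2 .
\end{equation}

\step{6}{Conclusion.}

We start with Theorem \ref{th1}. Choose $R\le1$ so small that $2R^2<T^*$, $[\omega]_R\le1$, and $\|u(t)-\omega\|_{\Bi}\le M$ for $t\ge T^*-2R^2$. Then $u(t+\cdot)\in\cA(CM,R)$ for all $t\in\,]T^*-R^2,T^*[$. Let $\eps$ be the number attached to $CM$ in Step 5.

By Step 1, $\sup_x\int_{B(x,R/4)}|u(t)|^2$ stays bounded as $t\to T^*$. The kernels of $S_0\mathbb P\nabla$ and of each $\Delta_j\mathbb P\nabla$ are $O((1+|x|)^{-n-1})$. By (NS), $\partial_tS_0u$ and each $\partial_t\Delta_ju$ are therefore bounded near $T^*$, so every block of $u(t)$ converges uniformly. Since $u(t)$ is bounded in $\Bi$, it converges in $\mathcal S'$ to some $u^*\in\Bi$, and the first inequality in \eqref{main1} holds. The second holds because $\omega\in\mathbf b$.

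Fix $r\le\eps R$. By \eqref{leray}, condition \eqref{range} holds for $u(t+\cdot)$ when $t$ is close to $T^*$. One of the finitely many $j$ with $\eps\le2^jr\le1/\eps$ is then active along a sequence of times tending to $T^*$, and so $\|\Delta_ju^*\|_\infty\ge\eps2^j$. Letting $r\to0$, we obtain
\[
\limsup_{j\to\infty}2^{-j}\|\Delta_ju^*\|_\infty\ge\eps .
\]
By \eqref{leray} and \eqref{count}, $u(t)$ has at least $\eps\log\frac1{T^*-t}$ active indices when $t$ is close to $T^*$. Hence
\[
\|u(t)\|_{\Bq}\ge\eps^2\Big(\log\frac1{T^*-t}\Big)^{1/q}.
\]
Since $\eps^2\ge1/\exp^{(\kappa)}(M^C)$ for a suitable $C$, Theorem \ref{th1} follows.

For Theorem \ref{th2}, let $R=\min(1,\sqrt{T^*}/2)$. For $T^*/2\le t<T^*$ put
\[
M(t)=2+C\sup_{T^*/4\le t'\le t}\|u(t')\|_{\Bq}<\infty ,
\]
with $C$ such that $u(t+\cdot)\in\cA(M(t),R)$. Let $\eps$ be the number attached to $M(t)$ in Step 5. The field $u(t)$ has at most $(M(t)/\eps)^q\le\eps^{-2q}$ active indices. So \eqref{leray} and \eqref{count} give, for $t$ close to $T^*$,
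\[
\log\frac1{T^*-t}\le3\eps^{-3q}=3\big(\exp^{(\kappa)}(M(t)^{C_4})\big)^{15q}.
\]
Taking $\kappa$ logarithms, we get, for $t$ close to $T^*$,
\[
M(t)\ge\Big(\log^{(\kappa+1)}\frac1{T^*-t}\Big)^{2c},\qquad c=\frac1{4C_4}.
\]
If the upper limit in Theorem \ref{th2} were finite for this $c$, we would have $M(t)=O\big((\log^{(\kappa+1)}\frac1{T^*-t})^{c}\big)$, because the iterated logarithm increases to infinity. This contradiction ends the proof. \qed

\end{document}
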